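\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\newcommand{\ceil}[1]{\lceil#1\rceil}
\newenvironment{procedure}[1]{\par\medskip\hrule\smallskip\noindent\textbf{#1}\par\smallskip\hrule\smallskip\noindent\ignorespaces}{\par\smallskip\hrule\medskip}

\title{Small cuts in short cutting-plane proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how large the coefficients of a short cutting-plane proof have to be. The classical bound of Cook, Coullard and Tur\'an on their bit size grows with the length of the proof. Dadush and Tiwari asked for a bound that depends only on the input system. We give two such bounds.

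For a polytope in $[0,k]^n$, we show that any Chv\'atal--Gomory cut can be replaced by $O(n^6k^2\log^2(nk))$ cuts whose coefficients have $O(n\log(nk))$ bits. For $k=1$ this number of bits is optimal up to a constant factor. A polynomial dependence on $k$ in the number of cuts cannot be avoided.

To handle general integer programs, where $k$ can be exponential in the input size, we then use the largest absolute value $\alpha$ of an input coefficient. If a polytope has a cutting-plane proof of integer infeasibility of length $\ell$, then it has one of length $O(n^5\ell^4)$ in which every coefficient has $O(n^9\log^2(n\alpha))$ bits. This answers the question of Dadush and Tiwari for all rational polytopes.
\end{abstract}

\section{Introduction}

Cutting planes are a basic tool of integer programming, and a standard way of proving that a system of linear inequalities has no integer solution \cite{Gom58,Chv73,CCT87}. We write inequalities as $g\le0$, where $g(x)=a^\top x+b$. The function $g$ is \emph{integral} if $a\in\Z^n$ and $b\in\Z$, and its \emph{norm} is $\norm g:=\max\{\norm a_\infty,|b|\}$. We are given a polytope
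\begin{equation}\label{eq:P}
P=\{x\in\R^n\mid g(x)\le0\text{ for all }g\in\G\},
\end{equation}
where $\G$ is a finite set of integral functions of norm at most $\alpha$.

If $g$ is integral and $g<1$ on a polytope $Q$, then every integer point of $Q$ satisfies $g\le0$. We call $g$ a \emph{Chv\'atal--Gomory cut}, or simply a \emph{cut}, for $Q$. A \emph{derivation} from $P$ is a sequence $h_1,\dots,h_\ell$ such that $h_t$ is a cut for $P_{t-1}$, where $P_0:=P$ and $P_t:=P_{t-1}\cap\{h_t\le0\}$. Its \emph{length} is $\ell$ and its \emph{norm} is $\max_t\norm{h_t}$. It is a \emph{refutation} if $P_\ell=\emptyset$. A derivation from $P$ is also a derivation from every polytope contained in $P$.

Must a short refutation use large numbers? Cook, Coullard and Tur\'an \cite{CCT87} showed that every refutation can be rewritten, with the same length $\ell$, so that its bit size is polynomial in $\ell$ and in the size of the input. In their argument each cut can be about $n$ times larger than the previous ones. For a refutation of exponential length, this allows exponentially many bits in a single coefficient. Cook \cite{Coo90} showed that there is always a refutation that can be carried out in polynomial space, but its length is not related to that of a shortest refutation.

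For branching proofs, also known as stabbing planes \cite{Bea18}, more is known. Dadush and Tiwari \cite{DT20} proved that a branching proof for a convex set in an $\ell_1$-ball of radius $R$ can be rewritten, with $O(n)$ times as many nodes, so that all coefficients are at most $(10nR)^{(n+2)^2}$. Their rewriting does not turn cutting-plane proofs into cutting-plane proofs. They asked ``whether one can give length independent bounds for CP proofs based only on the bit-complexity $L$ of the starting system'' \cite[Section~1.4]{DT20}. To our knowledge this has remained open, even for polytopes in $[0,1]^n$.

We show that such bounds exist, at the price of a polynomial increase in length. We start with polytopes in $[0,k]^n$. Here a \emph{preprocessing \& scaling procedure} replaces each cut by a number of cuts polynomial in $n$ and $k$, all of norm $(nk)^{O(n)}$. In particular, $O(n\log n)$ bits per coefficient suffice for cutting-plane refutations of CNF formulas. As a by-product, the exponent in the bound for branching proofs drops from $O(n^2)$ to $O(n)$.

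This does not cover general integer programs, since $k$ can be exponential in the input size. We show that the dependence on $k$ is necessary if the norm is to be bounded in terms of $n$ and $k$ alone. We then design an \emph{iterative procedure} that also uses $\alpha$. It leads to a refutation whose length is polynomial in $n$ and $\ell$, and whose coefficients have a number of bits polynomial in $n$ and $\log\alpha$.

Our procedures are existence arguments, and we do not bound their running time. Throughout, $n\ge2$, $k\ge1$ and $\alpha\ge2$ are integers, logarithms are in base two, and all hidden constants are absolute.

\section{Overview of the procedures and related work}

It is natural to replace a large cut by a Diophantine approximation. The approximation, however, is in general a cut only on some face of the current polytope. A cut on a face can be lifted by adding a multiple of the inequality that defines the face \cite{Sch80}. This multiple depends on the earlier cuts, so the coefficients start growing again.

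We deal with this using the two devices by which Del Pia and Michini \cite{DM22} made the length of a simplex path independent of the cost vector. The first device is to pass to a vector of moderate size and to approach it through its binary truncations. On $[0,k]^n$, each truncation leaves a gap of only $O(nk)$ for the next one. We close each unit of this gap by a cut that raises the lifting multiple by exactly one.

\begin{theorem}\label{th:1}
Let $P\subseteq[0,k]^n$ be a polytope and let $h$ be a cut for $P$. There is a derivation from $P$ of length in $O(n^6k^2\log^2(nk))$ and norm $(nk)^{O(n)}$ whose final polytope satisfies $h\le0$.
\end{theorem}

Applying Theorem~\ref{th:1} to each cut in turn rewrites any derivation, and the length remains linear in $\ell$.

The second device of \cite{DM22}, which goes back to Tardos \cite{Tar86}, is to inspect the dual solution of an approximate problem. If a dual variable is large, the corresponding constraint is set to equality and the process is repeated on that face. We apply it to each cut of the given refutation. When the dual variables are large, the cut matters only on a face. When they are small, the cut can be reached in few unit steps. This yields a refutation made of small inequalities, each asserted only on a face. A volume argument then shows that all of them can be lifted with bounded multiples.

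\begin{theorem}\label{th:2}
If the polytope \eqref{eq:P} has a refutation of length $\ell$, then it has a refutation of length in $O(n^5\ell^4)$ in which every coefficient has $O(n^9\log^2(n\alpha))$ bits.
\end{theorem}

Several ingredients are borrowed. Bit scaling was applied to cutting planes by Eisenbrand and Schulz \cite{ES03} to bound the Chv\'atal rank in $[0,1]^n$ by $O(n^2\log n)$, a bound recently improved to $O(n^2)$ by Del Pia \cite{Del26}. These results count rounds of cuts, and do not compare with the length of a given proof. Removing a halfspace one slice at a time, and reasoning on faces, appear in \cite{CCT87,DT20} and in the work of Fleming et al.\ \cite{Fle26}, who characterize cutting planes by branching on faces. These simulations rely on the lifting of \cite{Sch80} and do not control its multiples. Taking fractional parts of multipliers is the method of \cite{CCT87}. Lemma~\ref{l:FT} is a variant of the decomposition of Frank and Tardos \cite{FT87}. Dadush and Tiwari \cite{DT20} used that decomposition for branching proofs, and they repair leaves by cuts that lower the dimension, as we do in Lemmas~\ref{l:grid} and~\ref{l:clear}.

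We use standard facts on linear and integer programming from \cite{Sch86}, and the following two results.
\begin{itemize}
\item \emph{Flatness} \cite{KL88}. There is a constant $c_0\ge1$ with the following property. If $\Lambda$ is a lattice of full rank in a Euclidean space of dimension $d\ge1$, and $Q$ is a nonempty compact convex set disjoint from $\Lambda$, then some nonzero $w$ in the dual lattice $\Lambda^*$ has \emph{width} $\max_Qw^\top x-\min_Qw^\top x\le c_0d^2$.
\item \emph{Length} \cite{CCT87}. Every rational polytope in $\R^n$ without integer points has a refutation of length $n^{O(n)}$.
\end{itemize}

\section{The preprocessing \& scaling procedure}

In this section we prove Theorem~\ref{th:1}. We begin with the basic step, which is also used in Section~\ref{s:iter}.

\subsection{The basic step}

\begin{lemma}\label{l:basic}
Let $Q$ be a polytope, let $g,u$ be integral, and let $\mu\ge0$ and $G\ge1$ be integers. Assume that $u\le0$ and $g+\mu u\le G$ on $Q$, and that $g<1$ on $Q\cap\{u=0\}$. Then
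\[
g+(\mu+i)u-(G-i),\qquad i=1,\dots,G,
\]
is a derivation from $Q$. Its last cut is $g+(\mu+G)u$.
\end{lemma}

\begin{proof}
Before the $i$th cut, the current polytope satisfies $g+(\mu+i-1)u\le s$, where $s:=G-i+1\ge1$. Adding $u\le0$ gives $g+(\mu+i)u\le s$. Equality would force $u=0$ and $g=s\ge1$, which is excluded. Hence $g+(\mu+i)u-(s-1)<1$.
\end{proof}

\subsection{The scaling step}

Let $K:=nk+1$. For an integral function $g$ with $\norm g\le2^p$ and for $s=0,\dots,p$, let $g^s$ be obtained from $g/2^s$ by rounding down all $n+1$ coefficients. Then $g^0=g$ and $\norm{g^s}\le2^{p-s}$. Since $\floor y-2\floor{y/2}\in\{0,1\}$ for all $y\in\R$, on $[0,k]^n$ we have
\begin{equation}\label{eq:bits}
g^p\le K,\qquad 2^sg^s\le g,\qquad g^s\le2g^{s+1}+K\quad(s<p).
\end{equation}
We first lift a cut from a face with a multiple that does not depend on the polytope.

\begin{lemma}\label{l:lift}
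Let $Q\subseteq[0,k]^n$ be a polytope and let $g,u$ be integral with $\norm g\le2^p$. Assume that $u\le0$ on $Q$ and $g<1$ on $Q\cap\{u=0\}$. Then there is a derivation from $Q$ of length $K(p+1)$ and norm at most $2^p+K+K2^{p+1}\norm u$ whose last cut is $g+\mu u$ for some integer $\mu$.
\end{lemma}

\begin{proof}
Set $\mu_{p+1}:=0$ and $\mu_s:=2\mu_{s+1}+K$, so that $\mu_s<K2^{p+1}$. We derive $g^s+\mu_su\le0$ for $s=p,\dots,0$. By \eqref{eq:bits} and the previous stage, the current polytope satisfies $g^s+2\mu_{s+1}u\le K$. Also $g^s\le g/2^s<1$ on its face $u=0$. We apply Lemma~\ref{l:basic} with $G=K$.
\end{proof}

\begin{proposition}\label{p:scale}
Let $Q\subseteq[0,k]^n$ be a polytope and let $g$ be integral with $\norm g\le2^p$. Assume that $Q\cap\{g\ge1\}$ has a refutation $f_1,\dots,f_r$ of norm at most $2^p$. Then there is a derivation from $Q$ with last cut $g$, length at most $K(p+1)(rK(p+1)+1)$, and norm in $O(K^24^p)$.
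\end{proposition}

\begin{proof}
For $s=p,\dots,0$ and, for each $s$, for $j=K,\dots,1$, we pass from $g^s\le j$ to $g^s\le j-1$. By \eqref{eq:bits}, the inequality $g^s\le K$ holds when stage $s$ begins.

Let $u:=g^s-j$. By \eqref{eq:bits}, the face $u=0$ of the current polytope lies in $Q\cap\{g\ge1\}$. Thus $f_1,\dots,f_r$ is a refutation of this face. We lift $f_1,\dots,f_r$ in order by Lemma~\ref{l:lift}. Each lifted cut agrees with $f_i$ on $\{u=0\}$, so the face becomes empty. Now $u<0$ on the current polytope, and $u+1=g^s-(j-1)$ is a cut. The bounds follow from Lemma~\ref{l:lift} and $\norm u\le2^p+K$.
\end{proof}

\subsection{Polytopes without grid points}

Let $q:=\ceil{2c_0n^2}$. We call the points of $\frac1q\Z^n$ \emph{grid points}.

\begin{lemma}\label{l:grid}
A polytope $Q\subseteq[0,k]^n$ without grid points has a refutation of length at most $2n+1$ and norm $(nk)^{O(n)}$.
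\end{lemma}

\begin{proof}
Let $W:=(4nk)^n$. Suppose that, after $2j$ cuts, the current polytope $Q$ is nonempty and lies in $A:=\{v_1=\dots=v_j=0\}$. We maintain that the functions $v_i=a_i^\top x+b_i$ are integral, that $a_1,\dots,a_j$ are linearly independent, and that their Gram--Schmidt vectors $w_1,\dots,w_j$ have length at most $W+1$.

Assume first that $A$ has no integer point. By the integer Farkas lemma \cite[Corollary~4.1a]{Sch86}, some combination $\sum_iy_iv_i=a^\top x+b$ has $a\in\Z^n$ and $b\notin\Z$. Taking fractional parts, we may assume $0\le y_i<1$. The function $a^\top x+\ceil b$ is constant on $A$, with value in $(0,1)$. It is therefore a cut that leaves the empty set, and its norm is at most $1+\sum_i\norm{v_i}$.

Assume now that $A$ has an integer point. Since $Q$ is nonempty and has no grid point, $d:=\dim A\ge1$. Let $V$ be the linear space parallel to $A$, and let $\Lambda:=V\cap\Z^n$. Then $\Lambda^*$ is the orthogonal projection of $\Z^n$ onto $V$, and $\det\Lambda^*\le1$. By flatness applied to $\frac1q\Lambda$, some nonzero $w\in\Lambda^*$ has width at most $1/2$ on $Q$.

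If $\norm w_2\le W$, let $w_{j+1}:=w$. Otherwise, consider a box in $V$ centered at the origin, with half-length $W$ in the direction of $w$ and half-length $1/(4nk)$ in $d-1$ orthogonal directions. Its volume is at least $2^d$. By Minkowski's theorem it contains a nonzero vector $w_{j+1}\in\Lambda^*$. We have $w_{j+1}=\tau w+y$ with $|\tau|\le1$ and $\norm y_2\le\sqrt n/(4nk)$, and the diameter of $Q$ is at most $k\sqrt n$. In both cases, $w_{j+1}$ has width at most $3/4$ on $Q$ and length at most $W+1$.

Choose $a_{j+1}\in\Z^n$ with projection $w_{j+1}$. Subtracting integer multiples of $a_j,\dots,a_1$, we may assume that $a_{j+1}=w_{j+1}+\sum_{i\le j}\beta_iw_i$ with $|\beta_i|\le1/2$. Hence $\norm{a_{j+1}}_2\le n(W+1)$. The function $v_{j+1}:=a_{j+1}^\top x-\floor{\max_Qa_{j+1}^\top x}$ has norm $(nk)^{O(n)}$ and takes values in $(-1,1)$ on $Q$. We add the cuts $v_{j+1}$ and $-v_{j+1}$. This case occurs at most $n$ times.
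\end{proof}

\subsection{The preprocessing \& scaling procedure}

We can now combine the previous steps.

\begin{procedure}{Preprocessing \& scaling procedure}
\textbf{Input:} A nonempty polytope $P\subseteq[0,k]^n$ and a cut $h$ for $P$.\\
\textbf{Output:} A derivation from $P$ whose final polytope satisfies $h\le0$.
\begin{enumerate}
\item Write $h-1=\sum_{i=1}^ry_id_i$ with $r\le n+1$ and $y_i>0$, where each $d_i$ is integral, has norm at most $n!(qk)^n$, and is nonpositive at all grid points of $P$.
\item Derive $d_i\le0$ for $i=1,\dots,r$, using Lemma~\ref{l:grid} and Proposition~\ref{p:scale}.
\item Add the cut $h':=h-\sum_i(\ceil{y_i}-1)d_i$.
\end{enumerate}
\end{procedure}

\begin{proof}[Proof of Theorem~\ref{th:1}]
We may assume $P\ne\emptyset$. View affine functions as vectors in $\R^{n+1}$, and fix a closed orthant containing $h-1$. Consider the cone of functions $d$ in this orthant with $q\,d(z)\le0$ for every grid point $z\in P$. This cone is pointed and contains $h-1$. It is defined by integer inequalities with coefficients at most $qk$ in absolute value. By Cramer's rule, its extreme rays have integral generators of norm at most $n!(qk)^n$. Step~1 follows from Carath\'eodory's theorem.

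The polytope $P\cap\{d_i\ge1\}$ has no grid point. By Lemma~\ref{l:grid}, Proposition~\ref{p:scale} applies with a refutation of length at most $2n+1$ and with $p\in O(n\log(nk))$. So step~2 uses $O(n^2K^2p^2)=O(n^6k^2\log^2(nk))$ cuts of norm $(nk)^{O(n)}$.

The function $h'$ is integral, and $h'-1=\sum_iy_i'd_i$ with $y'_i:=y_i-\ceil{y_i}+1\in(0,1]$. Thus $\norm{h'}\le(nk)^{O(n)}$. At a point of the current polytope, all $d_i$ are nonpositive, and one of them is negative because $h<1$. Hence $h'<1$, and $h'$ is a cut. After adding it, we have $h\le h'\le0$.
\end{proof}

Lemma~\ref{l:grid} also improves the bound of \cite{DT20}. A \emph{branching proof} for $P$ is a binary tree in which each internal node splits into $g\le0$ and $g\ge1$ for an integral $g$, such that no point of $P$ satisfies all inequalities on the path to a leaf.

\begin{corollary}
If a polytope $P\subseteq[0,k]^n$ has a branching proof with $s$ nodes, then it has one with $O(ns)$ nodes in which all functions have norm $(nk)^{O(n)}$.
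\end{corollary}

\begin{proof}
For each $g$ in the tree, consider the following system in the coefficients of a function $g'$. For each grid point $z\in[0,k]^n$, require $qg'(z)\ge1$ if $g(z)>0$, and $qg'(z)\le q-1$ if $g(z)<1$. This system has the integer solution $g$. By \cite[Theorem~17.1]{Sch86}, it has an integer solution $g'$ of norm $(nk)^{O(n)}$. Replace each $g$ by $g'$. A grid point that reaches a leaf of the new tree reaches the same leaf of the old tree. So the new leaf polytopes have no grid points. We extend each leaf by the cuts of Lemma~\ref{l:grid}, viewing a cut as a split with one empty side.
\end{proof}

\subsection{Lower bounds}

We first note that the norm in Theorem~\ref{th:1} cannot be improved to $n^{o(n)}$.

\begin{remark}
There are full-dimensional $0/1$-polytopes $X\subseteq\R^n$ with a facet $d\le0$ whose coefficients are coprime integers and satisfy $\norm d\ge n^{n/2-o(n)}$ \cite{AV97,Zie00}. Let $P$ be defined by the cube, the other facets of $X$, and $d\le1/2$. Then $d$ is a cut for $P$. A derivation from $P$ whose final polytope satisfies $d\le0$ ends in $X$. It must therefore contain a positive integer multiple of $d$.
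\end{remark}

Next we show that a polynomial dependence on $k$ is needed, even for refutations in the plane. So the theorem of \cite{DT20}, with a loss in length that is independent of the radius, has no analogue for cutting planes.

\begin{proposition}\label{p:lower}
For all integers $k\ge2$ and $N\ge1$, there is a rational polytope in $[0,k]^2$ that has a refutation of length $3$, while every refutation of norm at most $N$ has length at least $\floor{k/2}$.
\end{proposition}

\begin{proof}
Let $c:=\floor{k/2}+1/2$ and $\varepsilon:=1/(2N)$. Let $P$ be the convex hull of $[0,k]\times[\varepsilon,1-\varepsilon]$ and the points $(c,0)$ and $(c,1)$. For a large integer $\mu$, the functions $x_1-\floor c+\mu(x_2-1)$, $x_2$, and $x_1-\floor c$ form a refutation.

Consider a derivation of norm at most $N$, and let $R_t:=[t,k-t]\times[0,1]$. We claim that $P_t\supseteq P\cap R_t$ for $t<\floor{k/2}$. This gives $(c,0)\in P_t$ and proves the proposition. Assume the claim for $t$, and let $g$ be the next cut. Each corner of $R_t$ is at vertical distance $\varepsilon$ from a point of $P_t$. So $g<2$ at the corners, and by integrality $g\le1$ on $R_t$. If $g$ depends on $x_1$, it follows that $g\le0$ on $R_{t+1}$. Otherwise $g$ takes integer values smaller than one at $(c,0)$ and $(c,1)$, and again $g\le0$ on $R_{t+1}$.
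\end{proof}

\section{The iterative procedure}\label{s:iter}

In this section we prove Theorem~\ref{th:2}. We may assume that the polytope \eqref{eq:P} is nonempty. By Cramer's rule, $P\subseteq[-R,R]^n$ with $R:=n!\alpha^n$. Let $m:=|\G|\le(2\alpha+1)^{n+1}$. We fix a shortest refutation $h_1,\dots,h_\ell$ of $P$, with polytopes $P_0,\dots,P_\ell$. By \cite{CCT87},
\begin{equation}\label{eq:logl}
\log\ell\in O(n\log n).
\end{equation}
From now on, a \emph{subspace} is a nonempty affine subspace of $\R^n$. A function \emph{vanishes} on a subspace if it is identically zero there.

\subsection{Local cuts}

We work with a growing list of pairs $(A,g)$, where $A$ is a subspace and $g$ is integral. Such a pair asserts $g\le0$ at the points of $A$. Initially the list consists of the pairs $(\R^n,g)$ with $g\in\G$. The following notions refer to the current list.
\begin{itemize}
\item $S$ is the set of points $x$ such that $g(x)\le0$ for every pair $(A,g)$ with $x\in A$.
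\item A function $g$ \emph{applies} to a subspace $B$ if there is a pair $(A,g)$ with $A\supseteq B$. We denote by $J(B)$ the set of functions that apply to $B$ and do not vanish on $B$.
\item $\Pi(B)$ is the polytope $\{x\in B\mid g(x)\le0\text{ for all }g\in J(B)\}$. Thus $S\cap B\subseteq\Pi(B)\subseteq P$, and $\Pi(B')\subseteq\Pi(B)$ for $B'\subseteq B$.
\item The subspace $\R^n$ is \emph{reachable}. If $B$ is reachable and $g$ applies to $B$, then $B\cap\{g=0\}$ is reachable whenever it is nonempty.
\end{itemize}
A pair $(B,g)$ is a \emph{local cut} if $B$ is reachable, $g\le1$ on $\Pi(B)$, and $g<1$ on $S\cap B$. A \emph{local refutation} is a sequence of local cuts, each appended to the list in turn, after which $S=\emptyset$.

We will turn $h_1,\dots,h_\ell$ into a local refutation of small norm. We do not try to keep $S$ inside $P_t$. We only do so for points that have some slack in every inequality that is not tight. Let
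\[
\delta_d:=\frac1{\ell\,(n+1)^{d+1}},\qquad d=0,\dots,n.
\]
For a subspace $B$ of dimension $d$ and for $t=0,\dots,\ell$, define the \emph{core}
\[
C_t(B):=\{x\in B\mid g(x)\le-t\delta_d\text{ for all }g\in J(B)\}.
\]
Our invariant is
\begin{equation}\label{eq:I}
C_t(B)\subseteq P_t\quad\text{for every subspace }B.\tag{$I_t$}
\end{equation}
It holds for $t=0$. Appending pairs can only shrink the cores, so $(I_t)$ remains true once it is established.

The procedure has two subroutines. The first one removes from $S$ a subspace that misses $P_t$. We refer to it as \emph{clearing} the subspace.

\begin{lemma}\label{l:clear}
Assume $(I_t)$, and let $F$ be reachable with $F\cap P_t=\emptyset$. Then one can append at most $\dim F+1$ local cuts so that $S\cap F=\emptyset$. Each of them uses the negative of a function already in the list.
\end{lemma}

\begin{proof}
Let $d:=\dim F$. By $(I_t)$, the core $C_t(F)$ is empty. By Farkas' lemma there are $y_g\ge0$, for $g\in J(F)$, with at most $n+1$ nonzero, such that
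\begin{equation}\label{eq:farkas}
\sum_gy_g(g+t\delta_d)=1\quad\text{on }F.
\end{equation}
Let $g^*$ have the largest multiplier $y^*$. On $\Pi(F)$ we get
\[
y^*g^*\ge\sum_gy_gg>-t\delta_d(n+1)y^*\ge-y^*.
\]
Hence $-g^*<1$ on $\Pi(F)$, and $(F,-g^*)$ is a local cut. After appending it, $S\cap F$ is contained in $F\cap\{g^*=0\}$. This set is either empty or a reachable subspace of smaller dimension that misses $P_t$. We conclude by induction.
\end{proof}

The second subroutine decomposes a cut into small functions. Let $\eta:=\delta_n\le1/2$ and $N:=\ceil{(nR+1)/\eta}$.

\begin{lemma}\label{l:FT}
For every integral $h$ there are integral functions $v_1,\dots,v_r$, with $1\le r\le n+2$ and norm at most $(n+3)N^{n+1}$, and reals $\lambda_1,\dots,\lambda_{r-1}\ge2$, such that:
\begin{enumerate}
\item[(i)] for $i<r$, we have $|h-\lambda_iv_i|\le\eta\lambda_i$ on $P\cap\{v_1=\dots=v_{i-1}=0\}$;
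\item[(ii)] $h=v_r$ on $\{v_1=\dots=v_{r-1}=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_1:=h$. If $e_i\ne0$, Dirichlet's theorem gives an integer $1\le p_i\le N^{n+1}$ and an integral $v_i$ with $\norm{e_i/\lambda_i-v_i}<1/N$, where $\lambda_i:=\norm{e_i}/p_i$. Note that $\norm{v_i}\le p_i$. Set $e_{i+1}:=e_i-\lambda_iv_i$. The zero coefficients of $e_i$ remain zero in $e_{i+1}$, and a coefficient of largest absolute value becomes zero. So there is a first index $r\le n+2$ with $e_r=0$ or $\lambda_r<2$. In either case $\norm{e_r}\le2N^{n+1}$.

We redefine $v_r:=h-\sum_{i<r}\floor{\lambda_i}v_i=e_r+\sum_{i<r}(\lambda_i-\floor{\lambda_i})v_i$. This gives (ii) and the bound on the norm. On the set in (i) we have $h-\lambda_iv_i=e_{i+1}$, and $|e_{i+1}|\le(nR+1)\lambda_i/N\le\eta\lambda_i$.
\end{proof}

We now state the procedure. Clearing an empty set means doing nothing.

\begin{procedure}{Iterative procedure}
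\textbf{Input:} The polytope $P$ and the refutation $h_1,\dots,h_\ell$.\\
\textbf{Output:} A local refutation of $P$.\\[2pt]
For $t=0,\dots,\ell-1$, perform the following \emph{round} with $h:=h_{t+1}$. Then clear $\R^n$.
\begin{enumerate}\setcounter{enumi}{-1}
\item Let $B:=\R^n$.
\item Let $d:=\dim B$. Find $y_g\ge0$, for $g\in J(B)$, with at most $n+1$ nonzero, such that
\begin{equation}\label{eq:dual}
h\le1+\sum_gy_g(g+t\delta_d)\quad\text{on }B\cap P.
\end{equation}
Let $Y:=\sum_gy_g$. If $Y\ge1/\delta_d$ go to step~2, and otherwise go to step~3.
\item Let $g^*$ have the largest multiplier. If $B\cap\{g^*=0\}$ is empty, end the round. Otherwise replace $B$ by this set and return to step~1.
\item Let $v_1,\dots,v_r$ be given by Lemma~\ref{l:FT}. For $i=1,\dots,r$, as long as the set $D_i:=B\cap\{v_1=\dots=v_{i-1}=0\}$ is nonempty, do the following. Append $(D_i,v_i-\ell)$. Then, for $s=\ell,\dots,1$, clear $D_i\cap\{v_i=s\}$ and append $(D_i,v_i-s+1)$. When all $i$ have been treated, end the round.
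\end{enumerate}
\end{procedure}

\subsection{Well-definedness}

\begin{lemma}\label{l:well}
If $(I_t)$ holds at the start of round $t$, then the round can be carried out, it terminates, and all appended pairs are local cuts.
\end{lemma}

\begin{proof}
Consider step~1. If $C_t(B)$ is nonempty, then $h<1$ on this polytope by $(I_t)$. A basic optimal dual solution of $\max\{h(x)\mid x\in C_t(B)\}$ then satisfies \eqref{eq:dual}. If $C_t(B)$ is empty, we take a certificate as in \eqref{eq:farkas} and multiply it by a sufficiently large number. This suffices because $P$ is bounded.

In step~2 we have $g^*\in J(B)$. So the new subspace is reachable and has smaller dimension. In particular, the round terminates.

In step~3, inequality \eqref{eq:dual} and $Y<1/\delta_d$ give $h\le1+t\le\ell$ on $\Pi(B)$. The subspace $D_1=B$ is reachable. So is each nonempty $D_{i+1}$, because $(D_i,v_i)$ has been appended. By Lemma~\ref{l:FT}, on $\Pi(D_i)\subseteq\Pi(B)$ we have $v_i\le\ell/2+\eta\le\ell$ for $i<r$, and $v_r=h\le\ell$. Thus $(D_i,v_i-\ell)$ is a local cut.

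Suppose that $(D_i,v_i-s)$ is in the list, with $s\ge1$. The set $F:=D_i\cap\{v_i=s\}$ is empty or reachable. On $F\cap P$ we have $h\ge\lambda_i(s-\eta)\ge1$ if $i<r$, and $h=s\ge1$ if $i=r$. Since $h<1$ on $P_t$, the set $F$ misses $P_t$, and it can be cleared by Lemma~\ref{l:clear}. Afterwards $v_i\le s$ on $\Pi(D_i)$ and $v_i<s$ on $S\cap D_i$. So $(D_i,v_i-s+1)$ is a local cut.
\end{proof}

\subsection{Correctness}

\begin{lemma}\label{l:correct}
If $(I_t)$ holds at the start of round $t$, then $(I_{t+1})$ holds at its end.
\end{lemma}

\begin{proof}
Let $B'$ be a subspace and let $x\in C_{t+1}(B')$ at the end of the round. Then $x\in C_t(B')\subseteq P_t$, and we only need to show $h(x)\le0$. Among the subspaces examined in step~1 during the round, let $B$ be the last one that contains $B'$, and let $d:=\dim B$.

Suppose first that step~2 was performed for $B$. We claim that
\begin{equation}\label{eq:slack}
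\sum_gy_g\,g(x)\le-Y(t+1)\delta_d.
\end{equation}
If $B'=B$, this follows from the definition of the core. Otherwise $\dim B'\le d-1$. By the choice of $B$, the function $g^*$ does not vanish on $B'$. Hence $g^*\in J(B')$ and $g^*(x)\le-(t+1)(n+1)\delta_d$. The multiplier of $g^*$ is at least $Y/(n+1)$. The other functions in the sum apply to $B'$, so they are nonpositive at $x$. This proves \eqref{eq:slack}. Together with \eqref{eq:dual}, it yields $h(x)\le1-Y\delta_d\le0$.

Suppose now that step~3 was performed for $B$. If all $v_i$ vanish on $B'$, then $h(x)=v_r(x)=0$. Otherwise, let $v_i$ be the first one that does not. Then $B'\subseteq D_i$ and the pair $(D_i,v_i)$ is in the list. So $v_i\in J(B')$ and $v_i(x)\le-\delta_n=-\eta$. By Lemma~\ref{l:FT}, we have $h(x)\le\lambda_i(v_i(x)+\eta)\le0$ if $i<r$, and $h(x)=v_r(x)<0$ if $i=r$.
\end{proof}

\begin{proposition}\label{p:local}
The iterative procedure produces a local refutation with $T\in O(n^2\ell^2)$ local cuts. All functions in the list have norm at most an integer $H\ge\alpha$ with $\log H\in O(n^2\log(n\alpha))$.
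\end{proposition}

\begin{proof}
By Lemmas~\ref{l:well} and~\ref{l:correct}, $(I_\ell)$ holds after the last round. Since $P_\ell=\emptyset$, Lemma~\ref{l:clear} applies to $\R^n$ and gives $S=\emptyset$. Each round appends at most $(n+2)(1+\ell(n+2))$ pairs. Clearing does not increase the largest norm, so we can take $H:=\max\{\alpha,(n+3)N^{n+1}+\ell\}$. By \eqref{eq:logl}, $\log N\in O(n\log(n\alpha))$.
\end{proof}

\subsection{Lifting the local cuts}

It remains to turn the local refutation into an ordinary one. We denote the list by $(A_j,g_j)$, where the indices $1-m,\dots,0$ correspond to $\G$ and the indices $1,\dots,T$ to the local cuts. We write $\Pi_t$ and $S_t$ for $\Pi$ and $S$ with respect to the pairs $j\le t$.

We may assume that $\Pi_{t-1}(A_t)\ne\emptyset$ for every $t\ge1$. Indeed, if this polytope is empty, then the pair $t$ removes no point from $S$. From then on it applies only to subspaces $B$ with $\Pi(B)=\emptyset$. So all such pairs can be deleted without affecting the other local cuts.

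We will define integers $\mu_j\ge0$, with $\mu_j:=0$ for $j\le0$, and we let $M$ be the largest of $1$ and all $\mu_j$. The definition of the $\mu_j$ will not involve $M$. For each subspace $B$ we define, by induction on the codimension,
\begin{equation}\label{eq:u}
u_B^t:=\sum_{\substack{j\le t\\A_j\supsetneq B}}Mu^t_{A_j}\;+\sum_{\substack{j\le t,\ A_j\supsetneq B\\g_j\text{ vanishes on }B}}\bigl(g_j+Mu^t_{A_j}\bigr).
\end{equation}
In particular $u^t_{\R^n}=0$. By induction, $u_B^t$ is integral, vanishes on $B$, and satisfies
\begin{equation}\label{eq:normu}
\norm{u^t_B}\le H\,(3(m+T)M)^n.
\end{equation}
Starting from $Q_0:=P$, we will derive polytopes $Q_t$ such that
\begin{equation}\label{eq:L}
g_j+\mu_ju^t_{A_j}\le0\quad\text{on }Q_t,\text{ for all }j\le t.\tag{$L_t$}
\end{equation}

\begin{lemma}\label{l:u}
Assume $(L_t)$. Then $Q_t\subseteq S_t$, and the following hold for every subspace $B$.
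\begin{enumerate}
\item[(i)] $u^t_B\le0$ on $Q_t$.
\item[(ii)] If $j\le t$ and $A_j\supsetneq B$, then $g_j\le-u^t_B$ on $Q_t$. If in addition $g_j$ vanishes on $B$, then $|g_j|\le-u_B^t$ on $Q_t$.
\end{enumerate}
Moreover, if $Q_{t+1}\subseteq Q_t$ satisfies $g_{t+1}+\mu_{t+1}u^t_{A_{t+1}}\le0$, then $(L_{t+1})$ holds.
\end{lemma}

\begin{proof}
Since $u^t_{A_j}$ vanishes on $A_j$, we have $Q_t\subseteq S_t$. By induction on the codimension and by $\mu_j\le M$, every term of \eqref{eq:u} is nonpositive on $Q_t$. This proves (i). It also shows that $u_B^t$ is at most each single term. Thus $g_j\le-Mu^t_{A_j}\le-u^t_B$. If $g_j$ vanishes on $B$, then also $-g_j\le-(g_j+Mu^t_{A_j})\le-u_B^t$. This proves (ii).

For the last statement, we show by induction on the codimension that $u_B^{t+1}\le u_B^t$ on $Q_{t+1}$. The terms of \eqref{eq:u} with $j\le t$ do not increase, by the induction hypothesis. The terms with $j=t+1$ are nonpositive, by the induction hypothesis, (i), and the assumption on $Q_{t+1}$. Now $(L_{t+1})$ follows because $\mu_j\ge0$.
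\end{proof}

Let $\Gamma:=(n+1)!H^n$. Consider the local cut $t\ge1$, and let $B:=A_t$. Since $B$ is reachable, it is the zero set of some functions $e_1,\dots,e_r$, each of the form $g_j$ with $j<t$ and $A_j\supsetneq B$. Choose an index $s$ with $0\le s<t$, to be specified later, and let $\theta:=\max\{g_t(x)\mid x\in\Pi_s(B)\}$. A basic optimal dual solution gives an identity
\begin{equation}\label{eq:rep}
g_t=\theta+\sum_{j\le s,\ A_j\supseteq B}y_jg_j+\sum_{i=1}^rz_ie_i,\qquad y_j\ge0,\qquad\sum_jy_j+\sum_i|z_i|\le\Gamma.
\end{equation}
The last bound follows from Cramer's rule. We set
\begin{equation}\label{eq:mu}
G_t:=\max\{1,\ceil\theta\},\qquad\mu_t:=\Bigl\lceil\Gamma+\sum_{j\le s,\ A_j=B}y_j\mu_j\Bigr\rceil+G_t.
\end{equation}

\begin{lemma}\label{l:step}
If $(L_{t-1})$ holds, then there is a derivation of length $G_t$ from $Q_{t-1}$ whose final polytope $Q_t$ satisfies $(L_t)$. Its norm is at most $H+G_t+M\norm{u_B^{t-1}}$.
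\end{lemma}

\begin{proof}
Let $u:=u_B^{t-1}$. On $Q_{t-1}$ we have $g_j\le-\mu_ju$ for $j<t$ with $A_j=B$. By Lemma~\ref{l:u}, we also have $u\le0$, $|e_i|\le-u$, and $g_j\le-u$ for $j<t$ with $A_j\supsetneq B$. Substituting in \eqref{eq:rep}, we obtain
\[
g_t+(\mu_t-G_t)u\le\theta\le G_t\quad\text{on }Q_{t-1}.
\]
Since $|e_i|\le-u$, the face $Q_{t-1}\cap\{u=0\}$ lies in $S_{t-1}\cap B$, where $g_t<1$. Lemma~\ref{l:basic} now derives $g_t+\mu_tu\le0$ with $G_t$ cuts, and Lemma~\ref{l:u} gives $(L_t)$.
\end{proof}

\subsection{Length and size of the refutation}

We still have to choose $s$. With $s=t-1$ we have $G_t=1$, but $\mu_t$ may be $\Gamma$ times the earlier multiples. An earlier $s$ avoids this growth, but $G_t$ may then be large. We show that one of the two choices is good, except in a few steps where a volume drops.

\begin{proposition}\label{p:mult}
The indices $s$ can be chosen so that $G_t\le2(n+1)T$ for all $t$, and $\log M\in O(n^2\log^2(T\Gamma))$.
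\end{proposition}

\begin{proof}
By \eqref{eq:mu}, $\mu_t$ depends only on the multiples of earlier pairs with the same subspace. So we fix a subspace $B$ among $A_1,\dots,A_T$ and consider only the local cuts with $A_t=B$.

Let $X_t:=\Pi_t(B)$, so that $X_0\supseteq X_1\supseteq\dots\supseteq X_T$. If $X_t$ has dimension $d\ge0$, let $\nu_t$ be the largest $d$-dimensional volume of a simplex in $X_t$, with $\nu_t:=1$ for $d=0$. The \emph{type} of $X_t$ is $(d,\floor{\log\nu_t})$. The empty set has its own type. The indices $t$ of a given type form an interval, which we call a \emph{phase}.

Each vertex of $X_t$ has rational coordinates with a common denominator at most $\Gamma$. Projecting a $d$-dimensional simplex spanned by vertices onto $d$ suitable coordinates, we get $\nu_t\ge\Gamma^{-(d+1)}/d!$. Also $\nu_t\le(2R\sqrt n)^d$ and $R\le\Gamma$. Hence there are $O(n^2\log\Gamma)$ phases.

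Let $\Omega:=2(n+1)T\Gamma$. Consider a phase $[t_0,t_1]$, and let $\bar\mu\ge1$ be an upper bound on the multiples $\mu_j$ with $A_j=B$ and $j<t_0$. It suffices to show that, within the phase, we can have $G_t\le2(n+1)T$ and $\mu_t\le\Omega^5\bar\mu$. We will use that $\Gamma+1+2(n+1)T+\Gamma\mu\le\Omega\mu$ for every $\mu\ge1$.

For $t=t_0$ we choose $s=t-1$. Then $\theta\le1$ by the definition of a local cut, and $\mu_{t_0}\le\Omega\bar\mu$. Since $X_{t-1}\ne\emptyset$ for each local cut $t$ on $B$, a phase of empty type contains no other such cut. So we may assume that $X_{t_1}\ne\emptyset$.

Let $p_0,\dots,p_d$ be the vertices of a simplex of volume $\nu_{t_1}$ in $X_{t_1}$, and let $c$ be its barycenter. For $j\le t_1$ with $A_j\supseteq B$, define the \emph{margin} $\rho_j:=-g_j(c)$. Then
\[
0\le\rho_j\le H(nR+1)\le\Gamma^2.
\]
The polytopes $X_{t_0}$ and $X_{t_1}$ have the same affine hull, and $\nu_{t_0}<2\nu_{t_1}$. Write a point $x\in X_{t_0}$ as $x=\sum_i\xi_ip_i$ with $\sum_i\xi_i=1$. Replacing $p_i$ by $x$ gives a simplex in $X_{t_0}$ of volume $|\xi_i|\nu_{t_1}$, so $|\xi_i|\le2$. As $g_j(p_i)\le0$ for all $i$, we obtain
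\begin{equation}\label{eq:margin}
g_j(x)\le2\sum_i|g_j(p_i)|\le2(n+1)\rho_j\quad\text{for all }x\in X_{t_0}.
\end{equation}
We call a local cut $t\in(t_0,t_1]$ on $B$ \emph{narrow} if $\rho_t\le T$, and \emph{wide} otherwise.

For a narrow cut we choose $s=t_0$. By \eqref{eq:margin}, $G_t\le2(n+1)T$. Only multiples with $j\le t_0$ occur in \eqref{eq:mu}, so $\mu_t\le\Omega^2\bar\mu$.

For a wide cut we choose $s=t-1$, so that $\theta\le1$ and $G_t=1$. Evaluating \eqref{eq:rep} at $c\in B$ gives
\[
\sum_jy_j\rho_j=\rho_t+\theta\le\rho_t+1.
\]
Let $\sigma$ be the largest ratio $\mu_j/\rho_j$ over the earlier wide cuts of the phase, with $\sigma:=0$ if there are none. These cuts contribute at most $\sigma(\rho_t+1)$ to the sum in \eqref{eq:mu}. All other multiples in that sum are at most $\Omega^2\bar\mu$. Therefore $\mu_t\le\sigma(\rho_t+1)+\Omega^3\bar\mu$. Since $\rho_t>T$,
\[
\frac{\mu_t}{\rho_t}\le\Bigl(1+\frac1T\Bigr)\sigma+\frac{\Omega^3\bar\mu}T.
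\]
By induction, the $i$th wide cut of the phase has ratio at most $((1+1/T)^i-1)\,\Omega^3\bar\mu$. As $i\le T$, this is at most $2\Omega^3\bar\mu$. Hence $\mu_t\le2\Omega^3\Gamma^2\bar\mu\le\Omega^5\bar\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Take the local refutation of Proposition~\ref{p:local}, and choose the indices $s$ as in Proposition~\ref{p:mult}. Condition $(L_0)$ holds for $Q_0=P$. We apply Lemma~\ref{l:step} for $t=1,\dots,T$ and concatenate the derivations. By Lemma~\ref{l:u}, $Q_T\subseteq S_T=\emptyset$, so the result is a refutation of $P$. Its length is at most $2(n+1)T^2\in O(n^5\ell^4)$.

By Proposition~\ref{p:local} and \eqref{eq:logl}, we have $\log(T\Gamma)\in O(n^3\log(n\alpha))$. Thus $\log M\in O(n^8\log^2(n\alpha))$. Also $\log m\in O(n\log\alpha)$. By Lemma~\ref{l:step} and \eqref{eq:normu}, the logarithm of the norm of the refutation is in
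\[
O\bigl(\log H+n\log((m+T)M)\bigr)\subseteq O\bigl(n^9\log^2(n\alpha)\bigr).\qedhere
\]
\end{proof}

\begin{remark}
Each cut is certified by a basic dual solution, and the final infeasibility by a basic Farkas certificate. Each of these has at most $n+1$ nonzero entries. By Cramer's rule, in Theorem~\ref{th:2} they also have bit size polynomial in $n$ and $\log\alpha$. So every step of the certified proof has size polynomial in the size of the input, whatever the length of the proof.
\end{remark}

We close by comparing the two theorems. By Proposition~\ref{p:lower}, the dependence on $\alpha$ in Theorem~\ref{th:2} cannot be replaced by a dependence on the radius of $P$. On the other hand, Theorem~\ref{th:1} gives a length that is linear in $\ell$. We do not know whether the length in Theorem~\ref{th:2} can be reduced to $\ell$ times a polynomial in the size of the input.

\end{document}
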